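\documentclass[11pt]{scrartcl}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bone}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\allowdisplaybreaks

\title{Quantile Shares for Groups: \\ Universal Guarantees via Hypercontractivity and Prefix Discrepancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

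\maketitle

\begin{abstract}
We consider dividing indivisible goods among groups of agents who have arbitrary monotone utilities and possibly different entitlements. An agent receives her $q$-quantile share if, with probability at least $q$, she weakly prefers her bundle to a random one that contains each good with probability equal to her entitlement. For individual agents with equal entitlements, it was known that a constant $q$ can be guaranteed \emph{if} the rainbow Erd\H{o}s matching conjecture holds, and that no constant above $1/e$ can. We obtain a constant without the conjecture, for any number of agents and any entitlements. Moreover, for equal entitlements, we show that the best possible $q$ converges to $1/e$ as the number of agents grows. For groups, both guarantees are divided by the group size, and this loss is necessary up to logarithmic factors. Our proofs rely on a hypercontractive inequality for monotone functions and on a new one-sided discrepancy theorem for prefixes.
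\end{abstract}

\section{Introduction}

A household, a hospital ward, and a university department each receive a single bundle of goods, although their members may disagree about what the bundle is worth. \citet{ManurangsiSu22} determined how fair such a division can be when utilities are additive and the number of groups is constant. With $n$ agents in total, envy-freeness and proportionality can be guaranteed up to $\Theta(\sqrt{n})$ goods. They went on to ask what can be achieved for arbitrary \emph{monotone} utilities, and for groups with different \emph{entitlements}.

Envy-based guarantees have since been extended to monotone utilities for two groups \citep{HollenderMaMe25}. Share-based guarantees face a more basic difficulty, because the usual benchmarks collapse even for individual agents. If two agents value only the entire set of goods, no fraction of the proportional share is attainable. If four goods form a $2\times 2$ grid, and one agent needs a full row while the other needs a full column, no fraction of the maximin share \citep{Budish11} is attainable either.

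\citet{BabichenkoFeHo24} proposed a way out. With $k$ recipients and additive utilities, the proportional share is the \emph{mean} utility of a random bundle that contains each good with probability $1/k$. Replacing the mean by the \emph{$q$-quantile} gives a benchmark that makes sense for every monotone utility. A union bound shows that $q=1/k$ can always be guaranteed to $k$ individuals, but this becomes vacuous as $k$ grows. Babichenko et al.\ showed that $q = 1/(2e)$ can be guaranteed \emph{assuming} the rainbow version of the Erd\H{o}s matching conjecture, an open problem in extremal set theory, and that no constant above $1/e$ can. \citet{JainMiRa26} raised the conditional guarantee to $1/e$. They also gave an unconditional guarantee for a weaker, ``thinned'' benchmark, in which each good appears with probability only $c/k$ for a small constant $c$. For the original benchmark, we know of no unconditional guarantee that stays bounded away from zero. Can all agents be given a constant quantile, whatever their preferences, and if so, what is the right constant?

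\subsection{Our Results}

We answer the first question affirmatively and the second asymptotically. We work with $k\ge 2$ groups of sizes $n_1,\dots,n_k$ and entitlements $w_1,\dots,w_k$; individual agents correspond to $n_1=\dots=n_k=1$. Formal definitions are given in \textbf{Section~\ref{sec:notions}}.

\begin{theorem}\label{thm:main-const}
For any number of groups, any entitlements, and any monotone utilities, there is an allocation in which, for every $i$, each agent in group~$i$ receives her $\frac{1}{6000\,n_i}$-quantile share.
\end{theorem}

\begin{theorem}\label{thm:main-opt}
For every $\eps\in(0,1/e)$, there exists $k_0$ with the following property. For any $k\ge k_0$ groups with equal entitlements and any monotone utilities, there is an allocation in which, for every $i$, each agent in group~$i$ receives her $\frac{1/e-\eps}{n_i}$-quantile share.
\end{theorem}

\begin{theorem}\label{thm:main-ub}
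For any $k\ge 2$ and $n'\ge 1$, there is an instance with $k$ equally entitled groups of $n'$ agents, all with binary additive utilities, in which no allocation gives every agent her $q$-quantile share for any $q > 32(1+\ln n')^2\ln(ek)/n'$.
\end{theorem}

The guarantees do not depend on the number of goods, and they hold without removing or adding any good. The constant $1/e$ in Theorem~\ref{thm:main-opt} is optimal, by the following example of \citet{BabichenkoFeHo24}. If $k$ individuals share $k-1$ goods, each worth $1$ to everyone, then someone receives nothing, whereas the random bundle is empty with probability only $(1-1/k)^{k-1}$. Hence, \emph{the largest quantile that can be guaranteed to $k$ individuals with monotone utilities converges to $1/e$}. Theorem~\ref{thm:main-opt} also yields an asymptotic form of the rainbow Erd\H{o}s matching conjecture for product measures, valid all the way up to the density $1/k$ of a perfect matching (Corollary~\ref{cor:emc}).

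The two positive results have independent proofs. In \textbf{Section~\ref{sec:const}}, we prove Theorem~\ref{thm:main-const} by merging the groups two at a time. A union bound would double the probability of dissatisfaction at every merge, but hypercontractivity shows that this probability stays small throughout. In \textbf{Section~\ref{sec:opt}}, we reduce Theorem~\ref{thm:main-opt} to a discrepancy problem on prefixes, which we solve by linear programming on the first $O(k)$ goods and by Gaussian geometry on the rest. Theorem~\ref{thm:main-ub} is proved in \textbf{Section~\ref{sec:ub}}.

\subsection{Further Related Work}

For groups with additive utilities, the bounds of \citet{ManurangsiSu22} were sharpened by \citet{CaragiannisLaSh25}, \citet{ManurangsiMe25}, \citet{Duprelatour26}, and \citet{ShekhovtsovSoCh26}, while \citet{ManurangsiSu24} studied ordinal maximin shares. Non-additive discrepancy was introduced by \citet{HollenderMaMe25} and \citet{DuprelatourFu25}. For individuals, approximate maximin shares have been obtained under subadditivity \citep{Feige25,LiSu26}, an assumption that rules out complementary goods. \citet{BabichenkoFeHo24} proved constant quantile guarantees for additive, unit-demand, and matroid-rank utilities.

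The matching conjecture of \citet{Erdos65} concerns the largest uniform family without $k$ pairwise disjoint members. Its rainbow version takes one member from each of $k$ families \citep{HuangLoSu12}. Exact results are known when the $k$ members would cover a sufficiently small constant fraction of the ground set. This fraction is about $1/2$ in the work of \citet{Frankl13} and, for large $k$, about $3/5$ in that of \citet{FranklKu22}; smaller fractions are known for the rainbow version \citep{KeevashLiLo21,Kupavskii23}. Quantile shares correspond to the case where the fraction is~$1$.

Several of our ingredients come from earlier work. Shifting and the view of sets as lattice paths are standard in this area \citep{Frankl87}, and \citet{KeevashLiLo21} brought hypercontractivity to rainbow matchings. The connection between small-deviation inequalities and \emph{fractional} matchings is due to \citet{AlonFrHu12}, and \citet{BabichenkoFeHo24} used such an inequality for additive utilities. To our knowledge, the merging argument and the use of Gaussian geometry to pass from fractional to integral matchings are new.

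\section{Preliminaries}

Let $G=[m]$ be the set of goods, where $[t]:=\{1,\dots,t\}$. There are $k\ge 2$ groups. Group~$i$ consists of $n_i\ge 1$ agents and has entitlement $w_i>0$, where $\sum_i w_i=1$. Its $j$th agent has a utility function $u^{(i,j)}:2^G\to\R$, which is \emph{monotone}: $u^{(i,j)}(S)\le u^{(i,j)}(S')$ whenever $S\subseteq S'$. An \emph{allocation} is an ordered partition $(A_1,\dots,A_k)$ of $G$, and all members of group~$i$ enjoy the bundle $A_i$.

We write $\mu_p$ for the distribution of a random subset that contains each element independently with probability $p$; the ground set will be clear from context. A family $\cD\subseteq 2^G$ is a \emph{down-set} if it is closed under taking subsets.

\subsection{Fairness Notions}
\label{sec:notions}

The following definition is due to \citet{BabichenkoFeHo24} in the case of equally entitled individuals.

\begin{definition}
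An allocation gives the $j$th agent of group~$i$ her \emph{$q$-quantile share} if
\[
\Pr_{X\sim\mu_{w_i}}\left[u^{(i,j)}(X)\le u^{(i,j)}(A_i)\right]\ge q.
\]
\end{definition}

Call $q\in(0,1)$ \emph{avoidable} for $(w_1,\dots,w_k)$ if, for every $m$ and all down-sets $\cD_1,\dots,\cD_k\subseteq 2^{[m]}$ with $\mu_{w_i}(\cD_i)\le q$, there is an allocation with $A_i\notin\cD_i$ for all $i$.

\begin{proposition}\label{prop:reduction}
If $q$ is avoidable for $(w_1,\dots,w_k)$, then there is always an allocation in which, for every $i$, each agent in group~$i$ receives her $(q/n_i)$-quantile share.
\end{proposition}

\begin{proof}
Let $\cD^{(i,j)}$ consist of the bundles that fail to give the $j$th agent of group~$i$ her $(q/n_i)$-quantile share. By monotonicity, this is a down-set. If it is nonempty, let $S$ be her favorite bundle in it. Then $\mu_{w_i}(\cD^{(i,j)})\le \Pr[u^{(i,j)}(X)\le u^{(i,j)}(S)]<q/n_i$. Now apply avoidability to the down-sets $\cD_i:=\bigcup_j\cD^{(i,j)}$.
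\end{proof}

\subsection{Probabilistic Tools}

The two results below are needed only in Section~\ref{sec:opt}. Let $\gamma$ denote the standard Gaussian measure on $\R^d$, and $\Phi$ the standard normal distribution function. The first result is Borell's extension of the inequality of \citet{Ehrhard83}.\footnote{Borell treats $\alpha K+\alpha' K'$ for all $\alpha,\alpha'>0$ with $|\alpha-\alpha'|\le 1\le\alpha+\alpha'$. We use the case $\alpha=\alpha'=1$.}

\begin{lemma}[\citep{Borell08}]\label{lem:borell}
Let $K,K'\subseteq\R^d$ be Borel sets with $\gamma(K),\gamma(K')\in(0,1)$ whose Minkowski sum $K+K'$ is also Borel. Then
\[
\Phi^{-1}(\gamma(K+K'))\ge\Phi^{-1}(\gamma(K))+\Phi^{-1}(\gamma(K')).
\]
\end{lemma}

The second is the sharp form of an inequality of \citet{Feige06}. Feige proved it with $1/13$ in place of $1/e$, and \citet{Garnett20} with $7/50$. The constant $1/e$, conjectured by Feige, was established by \citet{FuHaWa26} using a theorem of Vlassis and Thomas.\footnote{We use Lemma~\ref{lem:feige} as a black box: any constant valid there is valid in place of $1/e$ in Theorem~\ref{thm:main-opt}.}

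\begin{lemma}[\citep{FuHaWa26}]\label{lem:feige}
If $X_1,\dots,X_N$ are independent nonnegative random variables with $\E[X_g]\le 1$ for all $g$, then $\Pr\left[\sum_g (X_g-\E[X_g])<1\right]\ge 1/e$.
\end{lemma}

We will apply it in the following form, where $\bone_{g\in X}$ denotes an indicator.

\begin{corollary}\label{cor:feige}
Let $p\in(0,1)$, let $X\sim\mu_p$ be a random subset of a finite set $I$, and let $Y$ be an independent standard normal variable. For any nonnegative numbers $(a_g)_{g\in I}$ and $\lambda$,
\[
\Pr\left[\sum_{g\in I}a_g(\bone_{g\in X}-p)+\lambda Y\le 0\right]\ge\frac{1-p}{e}.
\]
\end{corollary}

\begin{proof}
Suppose first that $\lambda=0$. We may assume that some $a_g$ is positive, and rescale so that the largest coefficient is $a_{g^*}=1/p$. By Lemma~\ref{lem:feige}, the terms with $g\ne g^*$ sum to less than $1$ with probability at least $1/e$. Independently, the term of $g^*$ equals $-1$ with probability $1-p$.

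If $\lambda>0$, add $N$ elements to $I$, each with coefficient $\lambda/\sqrt{Np(1-p)}$, and apply the first case. As $N\to\infty$, their total contribution converges in distribution to $\lambda Y$. The bound passes to the limit because $(-\infty,0]$ is closed.
\end{proof}

\section{Constant Quantiles From Hypercontractivity}
\label{sec:const}

By Proposition~\ref{prop:reduction}, Theorem~\ref{thm:main-const} follows from the next statement.

\begin{theorem}\label{thm:avoid-const}
The value $1/6000$ is avoidable for all entitlements.
\end{theorem}

To see the idea, suppose that two groups of similar entitlement jointly receive a random bundle $Z$, and that no way of splitting $Z$ satisfies both. Then a \emph{random} split fails one particular group with probability at least about $1/2$. This is far above that group's overall failure probability, so $Z$ must be atypical. We show that such bundles are so rare that the merged group is dissatisfied less often than the bound we assumed for each of its parts.

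\subsection{A One-Sided Hypercontractive Inequality}

For $f:2^G\to[0,\infty)$, write $\|f\|_{r,p}:=(\E_{X\sim\mu_p}[f(X)^r])^{1/r}$. Let $P_\theta f(Z)$ be the expectation of $f(A)$, where $A$ retains each good of $Z$ independently with probability $\theta$. Note that if $Z\sim\mu_w$, then $A\sim\mu_{\theta w}$.

Hypercontractive inequalities for $\mu_w$ normally deteriorate as $w\to 0$. For non-increasing functions they do not, as \citet{NourdinPeYa20} observed on the Poisson space. We prove the version that we need directly.

\begin{lemma}\label{lem:hyper}
Let $\theta,w\in(0,1]$ and $1\le s\le r$ satisfy $\theta(r-1)\le s-1$. If $f:2^G\to[0,\infty)$ is non-increasing with respect to inclusion, then $\|P_\theta f\|_{r,w}\le\|f\|_{s,\theta w}$.
\end{lemma}

\begin{proof}
We first show that for $x_0\ge x_1\ge 0$,
\begin{equation}\label{eq:two-point}
\Big((1-w)x_0^r+w\big((1-\theta)x_0+\theta x_1\big)^r\Big)^{s/r}\le(1-\theta w)x_0^s+\theta w x_1^s.
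\end{equation}
By homogeneity, we may take $x_0=1$ and $x_1=1-y$ with $y\in[0,1]$. Recall that $(1-x)^a\le 1-ax$ for $a,x\in[0,1]$. In particular, $(1-\theta t)^{r-1}\ge(1-t)^{\theta(r-1)}\ge(1-t)^{s-1}$ for $t\in[0,1)$. The left-hand side of \eqref{eq:two-point} is therefore
\begin{align*}
\left(1-r\theta w\int_0^y(1-\theta t)^{r-1}\,dt\right)^{s/r}
&\le 1-s\theta w\int_0^y(1-\theta t)^{r-1}\,dt\\
&\le 1-s\theta w\int_0^y(1-t)^{s-1}\,dt,
\end{align*}
and the last expression equals the right-hand side.

We now induct on $m$; the case $m=0$ is trivial. For $S\subseteq[m-1]$, let $f_0(S):=f(S)$ and $f_1(S):=f(S\cup\{m\})$. Put $x_0:=\|f_0\|_{s,\theta w}$ and $x_1:=\|f_1\|_{s,\theta w}$, so that $x_0\ge x_1$. Conditioning on whether $m\in Z$, and then using the induction hypothesis and the triangle inequality, we get
\begin{align*}
\|P_\theta f\|_{r,w}^r
&=(1-w)\|P_\theta f_0\|_{r,w}^r+w\big\|P_\theta\big((1-\theta)f_0+\theta f_1\big)\big\|_{r,w}^r\\
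&\le(1-w)x_0^r+w\big((1-\theta)x_0+\theta x_1\big)^r.
\end{align*}
Since $\|f\|_{s,\theta w}^s=(1-\theta w)x_0^s+\theta wx_1^s$, inequality \eqref{eq:two-point} completes the induction.
\end{proof}

The indicator $\bone_\cD$ of a down-set is non-increasing. Hence, under the conditions of Lemma~\ref{lem:hyper}, Markov's inequality gives for every $\alpha>0$ that
\begin{equation}\label{eq:tail}
\Pr_{Z\sim\mu_w}\left[P_\theta\bone_\cD(Z)\ge\alpha\right]\le\alpha^{-r}\,\mu_{\theta w}(\cD)^{r/s}.
\end{equation}

\subsection{Merging the Groups}

\begin{proof}[Proof of Theorem~\ref{thm:avoid-const}]
Let $q_0:=1/6000$ and $q_1:=1/2000$, and let $\cD_1,\dots,\cD_k$ be down-sets with $\mu_{w_i}(\cD_i)\le q_0$. A \emph{team} is a nonempty set $J\subseteq[k]$, and its weight is $w_J:=\sum_{i\in J}w_i$. Let $\cD_J$ consist of the bundles that cannot be partitioned into sets $(A_i)_{i\in J}$ with $A_i\notin\cD_i$ for all $i\in J$. This is a down-set, and $\cD_{\{i\}}=\cD_i$.

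Starting from the $k$ singleton teams, repeatedly merge the two lightest teams, as in the algorithm of \citet{Huffman52}. We claim that every team $J$ that appears satisfies $\mu_{w_J}(\cD_J)\le q_1$. For $J=[k]$ we have $w_J=1$, so the claim gives $G\notin\cD_{[k]}$, which is the assertion of the theorem.

The claim holds for singletons. Suppose that it holds for teams $J$ and $J'$ that are merged, where $w_J\ge w_{J'}$. Let $w:=w_J+w_{J'}$ and $\theta:=w_J/w\ge 1/2$. Take $Z\in\cD_{J\cup J'}$. For every $A\subseteq Z$, we have $A\in\cD_J$ or $Z\setminus A\in\cD_{J'}$. Choosing $A$ to retain each good of $Z$ with probability $\theta$ gives
\[
P_\theta\bone_{\cD_J}(Z)+P_{1-\theta}\bone_{\cD_{J'}}(Z)\ge 1.
\]
Consequently,
\begin{equation}\label{eq:merge}
\mu_w(\cD_{J\cup J'})\le\Pr_{Z\sim\mu_w}\left[P_\theta\bone_{\cD_J}(Z)\ge\tfrac35\right]+\Pr_{Z\sim\mu_w}\left[P_{1-\theta}\bone_{\cD_{J'}}(Z)\ge\tfrac25\right].
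\end{equation}
As $1-\theta\le 1/2$, we may use \eqref{eq:tail} with $(s,r)=(2,3)$ to bound the second term by $(5/2)^3q_1^{3/2}\le 0.35\,q_1$. For the first term, we distinguish two cases.
\begin{itemize}
\item Case I: $J$ is a singleton. Then $P_\theta\bone_{\cD_J}(Z)$ has mean $\mu_{w_J}(\cD_J)\le q_0$, so the first term is at most $(5/3)q_0\le 0.65\,q_1$.
\item Case II: $J$ was formed by an earlier merge. Its two parts were the lightest teams at that time, so every other team then had weight at least $w_J/2$. Since $J'$ is a union of such teams, $w_{J'}\ge w_J/2$, that is, $\theta\le 2/3$. We may therefore use \eqref{eq:tail} with $(s,r)=(3,4)$, and the first term is at most $(5/3)^4q_1^{4/3}\le 0.65\,q_1$.
\end{itemize}
In both cases, \eqref{eq:merge} is at most $q_1$, which proves the claim.
\end{proof}

\section{The Optimal Quantile From Prefix Discrepancy}
\label{sec:opt}

By Proposition~\ref{prop:reduction}, Theorem~\ref{thm:main-opt} follows from the next statement.

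\begin{theorem}\label{thm:avoid-opt}
For every $\eps\in(0,1/e)$ and all sufficiently large $k$, the value $1/e-\eps$ is avoidable for $(1/k,\dots,1/k)$.
\end{theorem}

We derive it from a one-sided discrepancy theorem, in which the families are arbitrary.

\begin{theorem}\label{thm:prefix}
For every $\eps\in(0,1/e)$, there exists $k_0$ such that the following holds for all $k\ge k_0$ and all $m$. If $\cF_1,\dots,\cF_k\subseteq 2^{[m]}$ satisfy $\mu_{1/k}(\cF_i)\ge 1-1/e+\eps$, then there are sets $S_i\in\cF_i$ such that
\begin{equation}\label{eq:prefix}
\sum_{i\in[k]}|S_i\cap[t]|\le t\qquad\text{for all }t\in[m].
\end{equation}
\end{theorem}

For independent random sets, \eqref{eq:prefix} holds with equality in expectation, so there is no room to spare. Corollary~\ref{cor:feige} provides a fractional solution. However, sampling from it creates fluctuations at every scale $t$, and the number of scales is not bounded in terms of $k$. We therefore split the goods into a \emph{head} of $O(k)$ goods and a \emph{tail}. On the head, sampling suffices, and we can even save a few goods per group. On the tail, each random set behaves like a Brownian path, and Lemma~\ref{lem:borell} lets us choose paths whose fluctuations cancel exactly. The goods saved on the head pay for the error of this approximation.

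\subsection{From Prefixes to Allocations}

\begin{proof}[Proof of Theorem~\ref{thm:avoid-opt}, assuming Theorem~\ref{thm:prefix}]
Let $\cF_i:=2^G\setminus\cD_i$. A \emph{rainbow matching} is a choice of pairwise disjoint sets $A_i\in\cF_i$. It suffices to find one, since the leftover goods can be added to any bundle. Suppose that there is none.

We apply the standard shifting operation \citep{Frankl87,HuangLoSu12}. For goods $g<g'$, the \emph{shift} of a family replaces $g'$ by $g$ in each member that contains $g'$ but not $g$, unless the resulting set already belongs to the family. This preserves $\mu_{1/k}$. Moreover, shifting all $k$ families at once creates no rainbow matching. Indeed, let $A_1,\dots,A_k$ be one for the shifted families. Only a set containing $g$ can be new, so at most one set is new. If, say, $A_1$ is new, then replacing $g$ by $g'$ in it gives a member of $\cF_1$. If another set $A_i$ contains $g'$, then it was not moved by the shift, so replacing $g'$ by $g$ in it gives a member of $\cF_i$. We thus recover a rainbow matching for the original families.

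Each shift that changes a family decreases the total sum of the elements of its members. After finitely many shifts, we may therefore assume that every $\cF_i$ is closed under replacing an element of a member by a smaller element outside that member.

Take sets $S_i\in\cF_i$ satisfying \eqref{eq:prefix}, and list all of their elements, with multiplicity, in non-decreasing order. By \eqref{eq:prefix}, the $j$th entry of the list is at least $j$. Replace it by $j$, for $j=1,2,\dots$ in turn. Each step keeps the affected set in its family, and the final sets are pairwise disjoint. This is a contradiction.
\end{proof}

\subsection{The Tail}

Let $p\in(0,1)$, $\sigma:=\sqrt{p(1-p)}$, $h\ge 0$, and $d\ge 1$. For a family $\cG\subseteq 2^{[d]}$, let $K_h(\cG)$ be the set of all $\bx\in\R^d$ for which some $S\in\cG$ satisfies
\begin{equation}\label{eq:K}
|S\cap[t]|\le pt+\sigma(x_1+\dots+x_t)+h\qquad\text{for all }t\in[d].
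\end{equation}
The next lemma says that a \emph{constant} allowance $h$ is enough to pass to the Gaussian setting. Although the error of the Brownian approximation grows with $t$, it grows slowly enough to be absorbed by a small translation of the Gaussian vector.

\begin{lemma}\label{lem:gauss}
For every $\delta>0$, there exists $h\ge 1$ such that $\gamma(K_h(\cG))\ge\mu_p(\cG)-\delta$ for all $p$, $d$, and $\cG\subseteq 2^{[d]}$.
\end{lemma}

\begin{proof}
We use the Skorokhod embedding. Let $B$ be a standard Brownian motion and $\tau_0:=0$. Let $\tau_t$ be the first time after $\tau_{t-1}$ at which $B-B(\tau_{t-1})$ reaches $-p$ or $1-p$, and let $X$ consist of those $t\in[d]$ for which it reaches $1-p$. Then $X\sim\mu_p$ and $|X\cap[t]|=pt+B(\tau_t)$. The durations $\tau_t-\tau_{t-1}$ are independent, with mean $\sigma^2$ and second moment at most $4\,\E[B(\tau_1)^4]\le 4\sigma^2$ \citep[Theorem~14.1]{Kallenberg02}.

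Write $v_t:=\sigma^2t$. By Kolmogorov's maximal inequality, for every integer $j\ge 0$ and every $C>0$,
\[
\Pr\left[\max_{t\,:\,v_t\le 2^j}|\tau_t-v_t|>C\cdot 2^{3j/5}\right]\le\frac{4}{C^2\,2^{j/5}}.
\]
Choose $C=C(\delta)$ so that these bounds sum to at most $\delta/3$. For each $t$, the smallest $j\ge0$ with $v_t\le 2^j$ has $2^j\le 2(1+v_t)$. Hence, with probability at least $1-\delta/3$, we have $|\tau_t-v_t|\le 2C(1+v_t)^{3/5}$ for all $t$.

Next, consider the random variable
\[
\Lambda:=\sup\left\{\frac{|B(v')-B(v)|}{(1+v)^{2/5}}\;:\;v,v'\ge 0,\ |v'-v|\le 2C(1+v)^{3/5}\right\}.
\]
It is finite almost surely. To see this, note that for $v\in[\ell,\ell+1]$, both $v$ and $v'$ lie in a fixed interval of length $O_C((1+\ell)^{3/5})$. By the reflection principle, $B$ oscillates by more than $(1+\ell)^{2/5}$ on this interval with probability at most $4\exp(-\Omega_C((1+\ell)^{1/5}))$. These probabilities are summable over integers $\ell\ge0$, so the Borel--Cantelli lemma and the continuity of $B$ give finiteness. The law of $\Lambda$ depends only on $C$, so there is $H=H(\delta)\ge 1$ with $\Pr[\Lambda>H]\le\delta/3$. Altogether, with probability at least $1-2\delta/3$,
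\begin{equation}\label{eq:coupling}
|X\cap[t]|\le pt+B(v_t)+H(1+v_t)^{2/5}\qquad\text{for all }t\in[d].
\end{equation}

For $h\ge H$, let $\varphi(v):=\max\{H(1+v)^{2/5}-h,\,0\}$, so that $\varphi(0)=0$. Define $\by,\bb\in\R^d$ by
\[
y_t:=\frac{B(v_t)-B(v_{t-1})}{\sigma},\qquad b_t:=\frac{\varphi(v_t)-\varphi(v_{t-1})}{\sigma}.
\]
Then $\by$ has law $\gamma$, and $\sigma\sum_{\ell\le t}(y_\ell+b_\ell)=B(v_t)+\varphi(v_t)$. So whenever $X\in\cG$ and \eqref{eq:coupling} holds, we have $\by+\bb\in K_h(\cG)$. This happens with probability at least $\mu_p(\cG)-2\delta/3$.

Finally, the Cauchy--Schwarz inequality gives
\[
\|\bb\|_2^2\le\int_0^\infty\varphi'(v)^2\,dv\le H^2\int_{(h/H)^{5/2}-1}^\infty(1+v)^{-6/5}\,dv,
\]
which tends to $0$ as $h\to\infty$. Choose $h=h(\delta)$ so that $\|\bb\|_2\le\delta/3$. The total variation distance between $\by$ and $\by+\bb$ is at most $\|\bb\|_2$, and the lemma follows.
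\end{proof}

Define the \emph{score} of $\cG$ as $z(\cG):=\Phi^{-1}(\gamma(K_h(\cG)))$. The score of the empty family is $-\infty$. All other scores are finite, since $K_h(\cG)$ then has nonempty interior and lies in a half-space.

\begin{lemma}\label{lem:cancel}
Let $p=1/k$. If $\cG_1,\dots,\cG_k\subseteq 2^{[d]}$ satisfy $\sum_i z(\cG_i)>0$, then there are sets $S_i\in\cG_i$ such that $\sum_i|S_i\cap[t]|\le t+kh$ for all $t\in[d]$.
\end{lemma}

\begin{proof}
Each $K^i:=K_h(\cG_i)$ is a finite union of polyhedra, with nonempty interior, on which $x_1$ is bounded below. The same is true of their Minkowski sums. Applying Lemma~\ref{lem:borell} repeatedly, we obtain
\[
\gamma(K^1+\dots+K^{k-1})\ge\Phi\left(\sum_{i<k}z(\cG_i)\right)>\Phi(-z(\cG_k))=1-\gamma(-K^k).
\]
Hence $K^1+\dots+K^{k-1}$ intersects $-K^k$; that is, there are points $\bx^i\in K^i$ with $\sum_i\bx^i=\mathbf{0}$. Take $S_i\in\cG_i$ satisfying \eqref{eq:K} for $\bx^i$, and add up these $k$ inequalities.
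\end{proof}

\subsection{The Head}

It remains to choose the heads so that they satisfy \eqref{eq:prefix}, save $kh$ goods, and leave tails with a positive total score.

\begin{proof}[Proof of Theorem~\ref{thm:prefix}]
Let $\delta:=\eps/10$, and let $h$ be given by Lemma~\ref{lem:gauss}. Put $\beta:=\delta^2/h$ and $L:=\lceil h/\beta\rceil$, so that
\[
\beta\le 1/2,\qquad \beta L\ge h,\qquad \beta^2L\le 2\delta^2.
\]
Choose $M\ge L/\delta$ with $\Phi(-M)\le\delta$. All of these constants depend only on $\eps$. Let $k\ge 2/\delta$, and set
\[
p:=1/k,\qquad p':=(1-\beta)p,\qquad m_0:=\lceil\delta k\rceil,\qquad m_1:=Lk.
\]
We may assume that $m>m_1$, by appending elements on which membership in the families does not depend. The head is $[m_1]$, and we identify the tail with $[m-m_1]$, preserving the order. For $S\subseteq[m_1]$, let $\cG_{i,S}$ be the family of tail sets that extend $S$ to a member of $\cF_i$, and let $z_i(S):=z(\cG_{i,S})$.

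\paragraph{Step I: Creating slack.}
Let $I:=[m_1]\setminus[m_0]$, and let $X\sim\mu_{p'}$ be a random subset of $I$. We compare the law of $X$ with $\mu_p$ on $[m_1]$. Omitting $[m_0]$ costs at most $m_0p\le 1.5\,\delta$ in total variation distance. On $I$, the Kullback--Leibler divergence of $\mu_{p'}$ from $\mu_p$ is at most
\[
m_1\cdot\frac{(p-p')^2}{p(1-p)}\le 2\beta^2L\le 4\delta^2,
\]
which by Pinsker's inequality costs at most $\sqrt2\,\delta$. The two laws are thus within total variation distance $3\delta$.

Let $Y$ be a standard normal variable independent of $X$. By Lemma~\ref{lem:gauss},
\[
\Pr[Y\le z_i(X)]=\E\left[\gamma(K_h(\cG_{i,X}))\right]\ge\E\left[\mu_p(\cG_{i,X})\right]-\delta\ge\mu_p(\cF_i)-4\delta.
\]
We now truncate. Let $\Omega_i:=\{S\subseteq I: |S|\le M,\ z_i(S)\ge -M\}$ and $\bar z_i(S):=\min\{z_i(S),M\}$, and let $\cE_i$ be the event that $X\in\Omega_i$ and $Y\le\bar z_i(X)-\delta$. If $Y\le z_i(X)$ but $\cE_i$ fails, then $|X|>M$, or $|Y|\ge M$, or $Y$ lies in $(\bar z_i(X)-\delta,\bar z_i(X)]$. These three events have probability at most $L/M\le\delta$, at most $2\delta$, and at most $\delta$, respectively. Since $p'\le\delta/2$, it follows that
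\begin{equation}\label{eq:event}
\Pr[\cE_i]\ge\mu_p(\cF_i)-8\delta\ge 1-\frac1e+2\delta>1-\frac{1-p'}{e}.
\end{equation}
In particular, $\Omega_i$ is nonempty.

\paragraph{Step II: A fractional solution.}
We claim that for each $i$, there is a distribution $\pi_i$ on $\Omega_i$ with
\begin{equation}\label{eq:fractional}
\Pr_{S\sim\pi_i}[g\in S]\le p'\quad\text{for all }g\in I,\qquad\text{and}\qquad\E_{S\sim\pi_i}[\bar z_i(S)]\ge\delta.
\end{equation}
Otherwise, by linear programming duality, there are nonnegative numbers $(a_g)_{g\in I}$ and $\lambda$ such that
\[
\sum_{g\in I}a_g(\bone_{g\in S}-p')+\lambda(\delta-\bar z_i(S))>0\qquad\text{for all }S\in\Omega_i.
\]
On the event $\cE_i$, we have $-Y\ge\delta-\bar z_i(X)$, and therefore $\sum_{g}a_g(\bone_{g\in X}-p')+\lambda(-Y)>0$. As $-Y$ is standard normal, Corollary~\ref{cor:feige} gives $\Pr[\cE_i]\le 1-(1-p')/e$, contradicting \eqref{eq:event}.

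\paragraph{Step III: Rounding.}
Draw $S_i\sim\pi_i$ independently. We show that, with positive probability,
\begin{equation}\label{eq:head}
\sum_i\bar z_i(S_i)>0\qquad\text{and}\qquad\sum_i|S_i\cap[t]|\le(1-\beta)t\quad\text{for all }t\in[m_1].
\end{equation}
For $t\le m_0$, the second sum is zero. For $t>m_0$, by \eqref{eq:fractional}, its mean is at most $(1-\beta)(t-m_0)\le(1-\beta)t-\delta k/2$, and its terms lie in $[0,M]$. The first sum has mean at least $\delta k$, and its terms lie in $[-M,M]$. By Hoeffding's inequality, each condition in \eqref{eq:head} fails with probability at most $\exp(-\delta^2k/(2M^2))$. There are $Lk+1$ conditions, so they can all be met once $k$ is large in terms of $\eps$.

Fix sets $S_i$ satisfying \eqref{eq:head}. Then $\sum_i|S_i|\le m_1-\beta Lk\le m_1-kh$ and $\sum_i z_i(S_i)>0$. By Lemma~\ref{lem:cancel}, there are tail sets $S_i'\in\cG_{i,S_i}$ that together contain, with multiplicity, at most $t+kh$ of the first $t$ tail elements, for every $t$. The sets $S_i\cup S_i'$ belong to $\cF_i$ and satisfy \eqref{eq:prefix}.
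\end{proof}

We record the consequence for the matching conjecture. The family of all sets that meet $[k-1]$ has measure $1-(1-p)^{k-1}$ and contains no $k$ pairwise disjoint members, so the exponent below is asymptotically optimal.

\begin{corollary}\label{cor:emc}
For every $\eps>0$, there exists $k_0$ such that the following holds for all $k\ge k_0$, all $m$, and all $p\in(0,1/k]$. If $\cF_1,\dots,\cF_k\subseteq 2^{[m]}$ satisfy $\mu_p(\cF_i)\ge 1-(1-p)^{(1+\eps)k}$, then there are pairwise disjoint sets $S_i\in\cF_i$.
\end{corollary}

\begin{proof}
Let $\cD_i$ be the down-set of all sets that contain no member of $\cF_i$. For a down-set $\cD$ and $p\le p'<1$, the bound $\mu_p(\cD)\le(1-p)^c$ implies $\mu_{p'}(\cD)\le(1-p')^c$ \citep[Theorem~2.38, applied to complements]{Grimmett99}. Hence $\mu_{1/k}(\cD_i)\le(1-1/k)^{(1+\eps)k}\le e^{-1-\eps}$, and Theorem~\ref{thm:avoid-opt} applies.
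\end{proof}

\section{Upper Bounds for Large Groups}
\label{sec:ub}

The factor $1/n_i$ in our guarantees comes from the union bound in Proposition~\ref{prop:reduction}. To show that it can hardly be improved, we give each agent a set of desired goods such that every small bundle misses one of these sets. This adapts a random construction of \citet{Erdos64}; \citet{ManurangsiSu24} used similar covering designs for maximin shares.

\begin{proof}[Proof of Theorem~\ref{thm:main-ub}]
For an integer $r\ge 0$, let $\rho_r:=(1-1/k)^{kr}$. Note that $\rho_r\le e^{-r}$ and $\rho_r\le 4\rho_{r+1}$. Let $r$ be the largest integer with $n'\rho_r>8r^2\ln(ek)$. Then $r\le\ln n'$, and maximality gives
\begin{equation}\label{eq:rho}
\rho_r\le 4\rho_{r+1}\le\frac{32(1+\ln n')^2\ln(ek)}{n'}.
\end{equation}
If $r=0$, the right-hand side is at least $1$ and there is nothing to prove.

Otherwise, let $b:=4r^2$, $m:=kb$, and $\ell:=kr$, so that $b,\ell\le m/2$. Choose sets $T_1,\dots,T_{n'}\subseteq[m]$ of size $\ell$ independently and uniformly at random. A fixed set of $b$ goods is disjoint from $T_j$ with probability
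\[
\prod_{t=0}^{\ell-1}\frac{m-b-t}{m-t}
=\rho_r\prod_{t=0}^{\ell-1}\left(1-\frac{tb}{(m-t)(m-b)}\right)
\ge\rho_r\left(1-\frac{2\ell^2b}{m^2}\right)=\frac{\rho_r}{2}.
\]
The probability that some set of $b$ goods meets every $T_j$ is therefore at most $(ek)^b\exp(-n'\rho_r/2)<1$. Fix sets $T_j$ for which this does not happen, and let $u^{(i,j)}(S):=|S\cap T_j|$ for all $i$ and $j$.

In any allocation, some group receives at most $b$ goods, so one of its agents has utility~$0$. Her utility for the random bundle is $0$ with probability exactly $\rho_r$. The theorem now follows from \eqref{eq:rho}.
\end{proof}

\section{Conclusion and Future Work}

We have shown that a constant quantile share can be guaranteed to individual agents with arbitrary monotone utilities and arbitrary entitlements, and that the optimal constant for equal entitlements tends to $1/e$. For groups, the guarantee is inversely proportional to the size of an agent's own group and is unaffected by the sizes of the others.

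Several questions remain. We have not determined the optimal quantile for a fixed number $k$ of individuals, for which the natural candidate is $(1-1/k)^{k-1}$. Nor do we know whether $1/e$ is the right constant for unequal entitlements; we did not optimize the value $1/6000$. For groups, a logarithmic gap separates Theorems~\ref{thm:main-const} and~\ref{thm:main-ub}. Finally, our proofs establish existence only, and it would be valuable to identify classes of utilities for which these allocations can be computed efficiently.

\end{document}
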